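# The Bochner–Krall problem for difference and q-difference operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the orthogonal polynomial sequences that are eigenfunctions of a difference operator of arbitrary finite order on a linear, $q$-linear, quadratic or Askey–Wilson lattice, with $q$ not a root of unity. Every such sequence arises from a second-order family by finitely many Christoffel and Geronimus transformations. We determine exactly which transformations are allowed. Neither positivity nor genericity of the parameters is assumed.

## 1. Introduction

Krall asked in 1938 which orthogonal polynomials are eigenfunctions of a differential operator of finite order. Castillo and Shapiro [CS] recently solved that problem. Askey [As] posed the corresponding problem for difference operators in 1991. For difference and $q$-difference operators the following was known.

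* **Order two.** The solutions are the families of the Askey scheme and its $q$-analogue [GH, VZ2, KLS].
* **Particular obstructions.** Bavinck, van Haeringen and Koekoek [BH, BK] found that adding a mass at $0$ to the Meixner or Charlier measure leads to equations of infinite order.
* **Constructions.** Higher-order $q$-examples were given by Grünbaum and Haine, Vinet and Zhedanov [VZ1], Haine and Iliev [HI], and, in great generality, Iliev [I]. Durán [D1] found the first examples on the linear lattice. His $\mathcal D$-operators [D2] have produced many further families [AD, DI1, DI2, D3, D4].

To my knowledge, no classification in arbitrary order was known on any of these lattices. Theorem 2.2 gives a necessary and sufficient classification on all four.

A related pattern appears in Álvarez-Nodarse and Durán [AD]. Each of their $\mathcal D$-operators governs a modification of a classical functional on one orbit of the shift. This is either a Christoffel transform along the progression through a zero of a coefficient of the second-order operator, or a mass at the fixed point $0$. We attach an invariant to each orbit and show that it controls all solutions. The most delicate existence statement (§5.4) is proved by a local version of their construction.

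Comparing local modules along an orbit is familiar from the theory of difference equations [vH, AB]. Dimension counts in bispectral algebras appear in [CY].

## 2. The classification

### 2.1 Operators and functionals

Up to affine changes the lattices are as follows. Here $h\neq0$, and $q\in\mathbb C^*$ is not a root of unity.

| lattice | $Z$ | $\tau z$ | $x(z)$ | $\iota z$ |
|---|---|---|---|---|
| linear | $\mathbb C$ | $z+h$ | $z$ | |
| $q$-linear | $\mathbb C$ | $qz$ | $z$ | |
| quadratic | $\mathbb C$ | $z+h$ | $z^2$ | $-z$ |
| Askey–Wilson | $\mathbb C^*$ | $qz$ | $z+z^{-1}$ | $z^{-1}$ |

We call the last two *folded*. A lattice is *additive* or *multiplicative* according to the form of $\tau$. Put $\mathbb F=\mathbb C(z)$, $Tf=f\circ\tau$ and $x_j=T^jx$.

The $x_j$ are distinct. By Vandermonde's determinant, the coefficients of an operator $\sum_{|j|\le r}f_jT^j$ are $\mathbb F$-linear combinations of its values on $1,x,\dots,x^{2r}$. In particular, an operator preserving $\mathbb C[x]$ has rational coefficients.

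Let $\mathcal A$ be the algebra of finite sums $\sum f_jT^j$, $f_j\in\mathbb F$, that preserve $\mathbb C(x)$. On a folded lattice this means commuting with $\iota$, that is, $f_{-j}=f_j\circ\iota$. Let $\mathcal A_r$ consist of the sums over $|j|\le r$. An operator is *primitive* if $\{j:f_j\ne0\}$ generates $\mathbb Z$. Every operator involving a nonzero shift becomes primitive when $\tau$ is replaced by a suitable power.

To a linear functional $u$ on $\mathbb C[x]$ attach the series
$$S=\sum_{n\ge0}u(x^n)x^{-n-1}.$$
**We always assume $S\notin\mathbb C(x)$.** By Kronecker's theorem, this means that infinitely many Hankel determinants are nonzero. If all are nonzero, $u$ is *regular* and has orthogonal polynomials $(p_n)_{n\geq0}$.

Call $D\in\mathcal A$ *triangular* if it preserves each space $\mathcal P_n$ of polynomials in $x$ of degree at most $n$. Let $\mathcal K(u)$ consist of the triangular $D$ such that
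$$u(p\,Dg)=u(g\,Dp)\qquad(p,g\in\mathbb C[x]),$$
and put $\mathcal K_r=\mathcal K(u)\cap\mathcal A_r$. For regular $u$, the elements of $\mathcal K(u)$ are exactly the operators having every $p_n$ as an eigenfunction. We call $u$ *Krall* if $\mathcal K(u)\ne\mathbb C$, and *classical* if $\mathcal K_1\neq\mathbb C$.

Two functionals are *equivalent* if $S'=\rho S+\rho'$ with $\rho,\rho'\in\mathbb C(x)$ and $\rho\ne0$. These transformations are generated by scalings, Christoffel steps $u\mapsto(x-\xi)u$, and their inverses, the Geronimus steps [Z].

The shift $T$ acts on $\mathbb F\otimes_{\mathbb C(x)}\mathbb C((1/x))$, which is the product of the completions of $\mathbb F$ at the poles of $x$. Inside it, the two-dimensional space
$$W=\mathbb F+\mathbb FS$$
depends only on the equivalence class. We show in Lemma 3.2 that $TW=W$ whenever $\mathcal K(u)$ contains a primitive operator.

### 2.2 Walks and admissibility

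Assume $TW=W$, and write $TS=RS+R'$ with $R,R'\in\mathbb F$.

**The tree at a point.** Let $\zeta_0\in Z$, and let $\mathcal O\subset\mathbb F$ be its local ring, with uniformizer $\epsilon$. The modules
$$[v]=\mathcal O+\mathcal Ov,\qquad v\in W\setminus\mathbb F,$$
represent each homothety class of rank-two free $\mathcal O$-submodules of $W$ exactly once. They are therefore the vertices of the Bruhat–Tits tree [S, II.1]. The neighbours of $[v]$ are the Christoffel neighbour $[\epsilon v]$ and the Geronimus neighbours $[(v+t)/\epsilon]$, $t\in\mathbb C$. The distance is
$$d(M,M')=d^+(M,M')+d^+(M',M),\qquad d^+(M,M')=\min\{m:\epsilon^mM'\subset M\}\geq 0.$$
The *vertex of $u$ at $\zeta_0$* is $[S]$.

**Infinite orbits.** Suppose the orbit $O=\{\zeta_k=\tau^k\zeta_0\}$ is infinite. The map $T^k$ carries the vertex of $u$ at $\zeta_k$ to the vertex
$$\Lambda_k=[T^kS]$$
of the tree at $\zeta_0$. We call $(\Lambda_k)$ the *walk* of $u$ on $O$. Consecutive terms need not be adjacent.

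We have $\Lambda_{k+1}=\Lambda_k$ whenever $R$ is a unit and $R'$ is regular at $\zeta_k$. So the walk is constant on all but finitely many orbits, and always
$$\Lambda_k=A\quad(k\ll0),\qquad \Lambda_k=B\quad(k\gg0).$$
The vertices $A,B$ depend only on the class. Let $\Gamma$ be the geodesic from $A$ to $B$, and $\ell$ its length. The distance formula shows that $A\cap B$ is a vertex of $\Gamma$.

On a folded lattice, call $O$ a *mirror orbit* if $\iota O=O$. There are two on the quadratic lattice and four on the Askey–Wilson lattice. All other infinite orbits, on any lattice, are *free*.

On a mirror orbit choose $\zeta_0$ so that $\iota\zeta_0=\zeta_a$ with $a\in\{0,1\}$. The involution $\sigma=\iota\tau^a$ fixes $\zeta_0$. It acts by substitution on $W$ and on the tree, and
$$\sigma\Lambda_k=\Lambda_{a-k},\qquad \sigma A=B.$$
It fixes $A\cap B$, which is therefore the midpoint of $\Gamma$. Thus $\ell$ is even.

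Choose $\epsilon$ with $\sigma\epsilon=-\epsilon$. By averaging, a $\sigma$-fixed vertex $M$ equals $[v]$ with either $\sigma v=v$ or $\sigma v=-v$. We call $M$ *even* or *odd* accordingly. If $M$ is even, $\sigma$ acts trivially on $M/\epsilon M$ and fixes every neighbour. If $M$ is odd, the only fixed neighbours are $[\epsilon v]$ and $[v/\epsilon]$.

**The origin.** The only fixed point of $\tau$ in $Z$ is the origin of the $q$-linear lattice. There we work in $\mathbb C((x))\otimes_{\mathbb F} W$, with $\mathcal O=\mathbb C[[x]]$.

Every series in $1+x\mathcal O$ has the form $Tg/g$ with $g$ a unit. After rescaling $S$ by a unit we may therefore assume $R=bx^s$. The map $T-bx^s$ is bijective on $\mathbb C((x))$ unless $s=0$ and $b=q^\alpha$ with $\alpha\in\mathbb Z$. In that case its cokernel is spanned by $x^\alpha$. Hence there is a basis $1,v$ of one of three types:

* *trivial:* $Tv=v$;
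* *split:* $Tv=bx^sv$, where $s\ne0$ or $b\notin q^{\mathbb Z}$;
* *logarithmic:* $Tv=v+1$.

Fix such a basis for the class. The vertex of $u$ at the origin is
$$[x^\alpha v+\mu],\qquad \alpha\in\mathbb Z,\quad \mu\in x^{-1}\mathbb C[x^{-1}].$$

**Definition.** The functional $u$ is *admissible* if it satisfies the following conditions.

1. On each free orbit, every $\Lambda_k$ lies on $\Gamma$.
2. On each mirror orbit:
   * if $\ell>0$, every $\Lambda_k$ is within distance one of an interior vertex of $\Gamma$;
   * if $A=B$ is odd, every $\Lambda_k$ is $A$ or one of its two fixed neighbours;
   * if $A=B$ is even, every $\Lambda_k$ is $A$.
3. At the origin of the $q$-linear lattice:
   * in the trivial type, $\alpha=0$ and $\mu=0$;
   * in the split type, $\mu=0$;
   * in the logarithmic type, $\alpha\ge0$, with $\mu$ arbitrary.

The next lemma shows that these local choices are independent, so the definition parametrizes the admissible functionals in a class.

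**Lemma 2.1.** Up to a scalar, a functional equivalent to $u$ is determined by its vertices. These may be changed arbitrarily at finitely many points. On a folded lattice the only constraints are that the choices be $\iota$-equivariant, and even at the fixed points of $\iota$.

*Proof.* The map $u'\mapsto\mathbb C[x]+\mathbb C[x]S'$ identifies the class, modulo scalars, with the rank-two free $\mathbb C[x]$-submodules of $\mathbb C(x)+\mathbb C(x)S$ that meet $\mathbb C(x)$ in $\mathbb C[x]$. Such a module is determined by its localizations, and finitely many of these can be prescribed by the Chinese remainder theorem. Where $z\mapsto x$ is unramified, the completed local rings in $x$ and in $z$ agree. At a ramification point, the modules obtained by extension of scalars are exactly those with an invariant basis. ∎

### 2.3 The main theorem

**Theorem 2.2.** On each of the four lattices the following are equivalent.

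(a) $\mathcal K(u)$ contains a primitive operator.

(b) $u$ is equivalent to a regular classical functional, and $u$ is admissible.

(c) For every sufficiently large $r$, $\mathcal K(u)$ contains an operator $\sum_{|j|\le r}f_jT^j$ with $f_rf_{-r}\ne0$.

If $TW=W$, they are also equivalent to $u$ being Krall.

Thus an orthogonal polynomial sequence is a sequence of eigenfunctions of a nonscalar difference operator if and only if its functional satisfies (b) for some power of $\tau$. Section 7 turns (b) into formulas for the functionals.

The proof compares two counts. Each orbit forces a minimum number of zeros on the extreme coefficients of the operator, and that number is smallest exactly in the admissible case. A nonzero rational function has as many zeros as poles, which gives necessity. Riemann–Roch gives sufficiency.

## 3. Operators acting on the series $S$

Call an operator *bounded* if it does not raise degrees on $\mathbb C((1/z))$.

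**Lemma 3.1.** Expand a nonzero operator at infinity as $E=\sum_{i\le I}z^ig_i(T)$, with Laurent polynomials $g_i$ and $g_I\ne0$. The following are equivalent.

1. $E$ is bounded.
2. $E$ does not raise the degree of any $x^n$, $n\ge0$.
3. For every $i>0$, we have $g_i=0$ in the multiplicative case, and $(t-1)^i\mid g_i(t)$ in the additive case.

The diagonal entries $\lambda_n$ of a triangular operator are given by a Laurent polynomial in $q^n$, respectively a polynomial in $n$.

*Proof.* In the multiplicative case $Ex^n=g_I(q^n)z^{n+I}+\cdots$, and $g_I(q^n)\neq0$ for almost all $n$.

In the additive case write $g_i(e^{hy})=\sum_kg_{ik}y^k$. The coefficient of $z^{n+m}$ in $Ez^n$ is
$$\sum_kg_{m+k,k}\,n(n-1)\cdots(n-k+1).$$
This polynomial in $n$ has infinitely many zeros exactly when all $g_{m+k,k}$ vanish. Apply this for $m>0$, and take $m=0$ for the diagonal. ∎

Put $\oint g=-(\deg x)^{-1}\sum\operatorname{Res}(g\,dx)$, summed over the poles of $x$. Here $\deg x\in\{1,2\}$ is the degree of the map $z\mapsto x$. On $\mathbb C((1/x))$, this functional is the coefficient of $x^{-1}$. So $u(p)=\oint Sp$.

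Write $dx=\eta\,dz$ in the additive case and $dx=\eta\,dz/z$ in the multiplicative case. Invariance of residues shows that the transpose for the pairing $\oint fg$ is
$$(fT^j)^t=\eta^{-1}\circ T^{-j}\circ f\eta.$$
Transposition preserves $\mathcal A$, since $\eta\circ\iota=-\eta$ on folded lattices. In $\mathbb C((1/x))$, the space $\mathbb C[x]$ is its own annihilator, and the annihilator of $x^n\mathbb C[[1/x]]$ is $x^{-n-2}\mathbb C[[1/x]]$. So $E\in\mathcal A$ is triangular if and only if $E^t$ is.

**Lemma 3.2.** Let $D=\sum f_jT^j\in\mathcal K(u)$ and $E=D^t=\sum e_jT^j$. Then
$$E(Sp)-S\,Dp\in\mathbb C[x]\quad(p\in\mathbb C[x]),\qquad e_jT^jS-f_jS\in\mathbb F. \tag{1}$$
If $f_j\ne0$, then $f_{-j}\ne0$ and $T^jW=W$.

*Proof.* By symmetry, $E(Sp)-S\,Dp$ annihilates $\mathbb C[x]$, so it is a polynomial. The Vandermonde argument, applied to $\sum(e_jT^jS-f_jS)T^j$, gives the second relation. Since $S\notin\mathbb F$, we have $f_j\ne0$ exactly when $e_j\ne0$. The latter is equivalent to $f_{-j}\ne0$. ∎

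**Lemma 3.3.** If $D,D'$ are triangular and $u(p\,Dg)=u(g\,D'p)$ for all polynomials $p,g$, then $D=D'$. Moreover, $\mathcal K(u)$ is a commutative algebra, and $\dim\mathcal K_r/\mathcal K_{r-1}\le1$.

*Proof.* The operator $X=D-D'$ is skew-symmetric. Let $\lambda_k$ be its diagonal entries. For infinitely many $n$ the form $u(pg)$ is nondegenerate on $\mathcal P_{n-1}$. For these $n$, the trace $\sum_{k<n}\lambda_k$ vanishes.

By Lemma 3.1, this trace is either a polynomial in $n$ or has the form $cn+G(q^n)$ with $G$ a Laurent polynomial. In the second case $G(q^n)$ is bounded or grows exponentially, so $c=0$, and then $G=0$. In both cases all $\lambda_k$ vanish.

For the same $n$, let $p_n$ be the monic polynomial of degree $n$ orthogonal to $\mathcal P_{n-1}$. Then $Xp_n$ lies in $\mathcal P_{n-1}$ and is orthogonal to it, so $Xp_n=0$. A nonzero difference operator has finite-dimensional kernel in $\mathbb F$. Hence $X=0$.

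Applying this to $D_1D_2$ and $D_2D_1$ shows that $\mathcal K(u)$ is a commutative algebra. If two elements of $\mathcal K_r$, $r\ge1$, have nonzero coefficients $f_r,f_r'$, commutation gives $T^r(f_r/f'_r)=f_r/f'_r$. So the ratio is constant. Finally, $f_r=0$ implies $f_{-r}=0$. ∎

**In §§4–5 we assume $TW=W$.** Define $R_j\in\mathbb F$ by $T^jS\equiv R_jS\pmod{\mathbb F}$. An operator $E=\sum e_jT^j$ acts on $W/\mathbb F\cong\mathbb F$ as
$$\widetilde E=\sum e_jR_jT^j.$$
Put $\Lambda=\mathbb C[x]+\mathbb C[x]S$.

## 4. A dimension count

**Lemma 4.1.** Transposition identifies $\mathcal K_r$ with
$$\{E\in\mathcal A_r:\ E\Lambda\subset\Lambda,\ \ E\text{ and }\widetilde E\text{ are bounded}\}.$$

*Proof.* One inclusion follows from (1), which also gives $\widetilde E=D$.

Conversely, such an $E$ preserves $\Lambda\cap\mathbb F=\mathbb C[x]$ and acts on $\Lambda/\mathbb C[x]$. Thus $E$, $E^t$ and $\widetilde E$ are triangular, and
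$$u(p\,\widetilde Eg)=\oint p\,E(Sg)=u(g\,E^tp).$$
Lemma 3.3 gives $E^t=\widetilde E\in\mathcal K_r$. ∎

Let $\mathcal O_\xi\subset\mathbb C(x)$ be the local ring at $\xi$. Define
$$\mathcal E_{r,\xi}=\{E\in\mathcal A_r:E\Lambda\subset\mathcal O_\xi\Lambda\}\quad(\xi\in\mathbb C),\qquad
\mathcal E_{r,\infty}=\{E\in\mathcal A_r:E,\widetilde E\text{ bounded}\}.$$

These are the stalks of a vector bundle $\mathcal E_r$ on the projective $x$-line. Indeed, $\{E\in\mathcal A_r:E\Lambda\subset\Lambda\}$ embeds in $\mathbb C[x]^{2r+1}$ by evaluation on $1,\dots,x^{2r}$. Clearing denominators shows that it spans $\mathcal A_r$ and has the stated localizations. The same evaluation shows that the stalk at infinity is finitely generated, and that stalk contains $x^{-m}E$ for any given $E\in\mathcal A_r$ and large $m$. By Lemma 4.1,
$$H^0(\mathcal E_r)\cong\mathcal K_r.$$

For $r\ge1$ and a point $\zeta$ of the projective $z$-line, put
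$$m_r^\pm(\zeta)=\min\{\operatorname{ord}_\zeta e_{\pm r}:E\in\mathcal E_{r,x(\zeta)}\}.$$
A generic $E$ attains both minima. For an orbit $O$ of $\tau$, including a fixed point, define
$$c_r(O)=\sum_{\zeta\in O}\bigl(m_r^+(\zeta)+m_r^-(\zeta)\bigr),\qquad c_r=\sum_Oc_r(O).$$

**Lemma 4.2.** $\displaystyle\dim\mathcal K_r\ \ge\ r+1-\frac1{\deg x}\sum_{j=1}^rc_j$.

*Proof.* The bundle $\mathcal E_0$ is trivial of rank one. The Euler characteristic $\chi$ is additive and is at most $\dim H^0$. So it suffices to prove
$$\chi(\mathcal G)\ge1-c_r/\deg x,\qquad\text{where }\mathcal G=\mathcal E_r/\mathcal E_{r-1}.$$

The sheaf $\mathcal G$ records the pair $(e_r,e_{-r})$. The finite stalks of $\mathcal E_r$ are stable under $E\mapsto E\circ x$. The stalk at infinity is stable under $E\mapsto x^{-1}\circ E\circ x$. So the stalks of $\mathcal G$ are stable under multiplication by $(x_r,x_{-r})$, respectively by $(x_r/x,x_{-r}/x)$.

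Suppose $x=z$. Then $\mathcal G$ lies in the direct sum of its two projections, and this sum has Euler characteristic $2-c_r$. Locally, $\mathcal G$ contains the sum multiplied by $x_r-x_{-r}$, or by $(x_r-x_{-r})/x$ at infinity. This multiplier is a unit except at one point, where it has a simple zero. The point is $0$ for the $q$-linear lattice and $\infty$ for the linear one. Since $\mathcal G$ surjects onto each projection, its colength is at most one. Hence $\chi(\mathcal G)\ge1-c_r$.

On a folded lattice $e_r$ determines $e_{-r}$. The functions $x,x_r$ generate the coordinate ring $\mathbb C[Z]$. Likewise $x_r/x$ generates the integral closure of $\mathcal O_\infty$ in $\mathbb F$. In the quadratic case this is because it equals $1+2rh/z+r^2h^2/x$. In the Askey–Wilson case it is because it separates the two simple poles of $x$. So $\mathcal G$ is the direct image of a line bundle on the $z$-line of degree $-\sum_\zeta m_r^+(\zeta)=-c_r/2$. Hence $\chi(\mathcal G)=1-c_r/2$. ∎

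## 5. The local computations

Define integers $\nu(O)$ by the following table. At a fixed point, $s$ denotes the order of $R$ there.

| orbit $O$ | $\nu(O)$ |
|---|---|
| free | $\ell$ |
| mirror | $-2$ if $A=B$ is even; otherwise $\ell$ |
| origin of the $q$-linear lattice | $-4$ in the trivial type; otherwise $\lvert s\rvert-2$ |
| $\infty$, additive case | $-4$ if $R(\infty)=1$; otherwise $\lvert s\rvert-2$ |
| a pole of $x$, multiplicative case | $\lvert s\rvert$ |

An equivalence replaces $R$ by $R\,T\rho/\rho$. So these integers depend only on the class. Admissibility imposes no condition at the poles of $x$.

**Proposition 5.1.**

(i) For all sufficiently large $r$ we have $c_r(O)\ge r\nu(O)$, with equality if and only if $u$ is admissible on $O$.

(ii) Suppose $O$ is a fixed point at which $u$ is admissible. If $O$ is a logarithmic origin, suppose also $\mu=0$. Then $c_1(O)\le\nu(O)$.

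The proof occupies the rest of this section.

### 5.1 Free orbits

First, for $\zeta\in Z$ we may compute $m_r^\pm(\zeta)$ using all operators $E=\sum_{|j|\le r}e_jT^j$ over $\mathbb F$ that satisfy $E\Lambda\subset\mathcal O_\zeta\Lambda$.

Only the folded case needs proof. Multiply $E$ by a unit at $\zeta$ so that
$$E\Lambda\subset\mathbb C[Z]\Lambda=\Lambda\oplus z\Lambda.$$
Write $E=E_1+zE_2$ with $E_1,E_2\in\mathcal A_r$. Then both $E_i$ preserve $\Lambda$, so the coefficients of $E$ have orders no smaller than the stated minima.

Now take $\zeta=\zeta_k$ on an infinite orbit, and write $T^kE=\sum_{|l-k|\le r}a_lT^l$. The condition on $E$ becomes
$$\sum_la_lT^lg\in\Lambda_k\qquad(g\in\Lambda).$$
Replace $g$ by $pg$, and choose $p\in\mathbb C[x]$ by Hermite interpolation. This separates the sum into independent conditions, one for each value taken by $x(\zeta_l)$.

On a free orbit these values are distinct, so the conditions are $a_l\Lambda_l\subset\Lambda_k$. Therefore
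$$m_r^\pm(\zeta_k)=d^+(\Lambda_k,\Lambda_{k\pm r}),\qquad c_r(O)=\sum_kd(\Lambda_k,\Lambda_{k+r}). \tag{2}$$

Suppose $\Lambda_k=A$ for $k<-n_0$ and $\Lambda_k=B$ for $k>n_0$, and take $r>2n_0+1$. Each residue class modulo $r$ meets $[-n_0,n_0]$ at most once. In a tree,
$$d(A,M)+d(M,B)=\ell+2d(M,\Gamma).$$
Summing over the residue classes gives
$$\sum_kd(\Lambda_k,\Lambda_{k+r})=r\ell+2\sum_kd(\Lambda_k,\Gamma). \tag{3}$$
This proves (i) on free orbits.

### 5.2 Mirror orbits

Here interpolation groups together the indices $l$ and $a-l$, and $T^{a-l}g=\sigma T^lg$ for $g\in\Lambda$. The top index $l=k+r$ has a distinct partner in $[k-r,k+r]$ exactly when $-r<k\le0$. For other $k$, the formula for $m_r^+$ in (2) still holds.

For $-r<k\le0$, the map $x$ is unramified at $\zeta_l$. So $T^l\Lambda$ is $\epsilon$-adically dense in $\Lambda_l$, and the condition is
$$(a_l+a_{a-l}\sigma)\Lambda_l\subset\Lambda_k.$$

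Suppose an operator $\phi=f+g\sigma$ maps a vertex $M'$ into a vertex $M$. Then so do
$$\epsilon\phi+\phi\epsilon=2\epsilon f,\qquad \epsilon\phi-\phi\epsilon=2\epsilon g\sigma.$$
Let $\pi,\pi':M'/\epsilon M'\to M/\epsilon M$ be the nonzero maps induced by $\epsilon^{d^+(M,M')}$ and by $\epsilon^{d^+(M,\sigma M')}\sigma$. The condition $\phi M'\subset M$ says that the reductions of $\epsilon f$ and $\epsilon g\sigma$ cancel. So the least possible order of $f$ is $d^+(M,M')-\theta(M,M')$, where $\theta(M,M')=1$ if $\pi,\pi'$ are proportional and $\theta(M,M')=0$ otherwise.

Using $m_r^-(\zeta_k)=m_r^+(\zeta_{a-k})$ and the symmetry of the walk, we obtain
$$c_r(O)=\sum_kd(\Lambda_k,\Lambda_{k+r})-2\sum_{-r<k\le0}\theta(\Lambda_k,\Lambda_{k+r}). \tag{4}$$

To compute $\theta$, identify the lines in $M/\epsilon M$ with the edges at $M$. If $M=M'$, then $\pi$ is invertible. Otherwise choose a basis $v_1,v_2$ of $M$ such that $v_1,\epsilon^{d(M,M')}v_2$ is a basis of $\epsilon^{d^+(M,M')}M'$. This shows that $\pi$ has rank one. Its image is the edge at $M$ pointing towards $M'$. Its kernel is the edge at $M'$ pointing towards $M$.

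Similarly, $\pi'$ is invertible if $M=\sigma M'$. Otherwise it has rank one, its image points towards $\sigma M'$, and its kernel points towards $\sigma M$.

Two rank-one maps are proportional exactly when their images and kernels agree. So for $M\notin\{A,B\}$, each of $\theta(M,B)$ and $\theta(A,M)$ equals $1$ exactly when both of the following hold:

* the paths from $M$ to $A$ and to $B$ begin with the same edge;
* the paths from $B$ to $M$ and to $\sigma M$ begin with the same edge.

Including the cases $M\in\{A,B\}$, the common value $\theta(M):=\theta(M,B)=\theta(A,M)$ is as follows.

* If $\ell>0$, then $\theta(M)=1$ exactly when $M\notin\Gamma$ and the vertex of $\Gamma$ nearest to $M$ is interior.
* If $A=B$ is odd, then $\theta(M)=1$ exactly when $M\ne A$ and the path from $A$ to $M$ passes through a fixed neighbour of $A$.
* If $A=B$ is even, then $\theta(M)=1$ for all $M$.

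In every case $\theta(A)=\theta(B)$ and $\nu(O)=\ell-2\theta(A)$. For large $r$, equations (3) and (4) give
$$c_r(O)=r\nu(O)+2\sum_k\bigl(d(\Lambda_k,\Gamma)-\theta(\Lambda_k)+\theta(A)\bigr).$$
Each summand is nonnegative, and vanishes exactly for the vertices allowed in the definition of admissibility. This proves (i) on mirror orbits.

### 5.3 Fixed points other than a logarithmic origin

**Multiplicative case, poles of $x$.** At $z=\infty$, Lemma 3.1 requires exactly that every $e_j$ and every $e_jR_j$ be regular. Since $\operatorname{ord}R_j=js$, we get $c_r(\{\infty\})=r|s|$ for all $r$. On the Askey–Wilson lattice both minima are attained because the orders of $e_r$ at $0$ and $\infty$ can be prescribed independently. The point $z=0$ then follows by symmetry.

**Additive infinity, and a trivial or split origin.** We treat these together by counting roots. A similar count is used for differential operators in [CS, Lemma 3.2].

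At infinity put $\epsilon=1/z$, and let $\Delta_I$ be the point $1$ with multiplicity $I$. At the origin put $\epsilon=x$ and $\Delta_I=\{1,q,\dots,q^{I-1}\}$.

At the origin, also put $w=x^\alpha v$, and define $R$, $R_j$ and $\widetilde E$ using $w$ in place of $S$. Let $\kappa\ge0$ be the pole order of $\mu$. By continuity, $E\in\mathcal E_{r,0}$ means that $E$ preserves $[w+\mu]$. The projections onto $\mathbb C((x))$ and $\mathbb C((x))w$ commute with $E$. So $E$ preserves each of
$$\mathcal O,\qquad x^{-\kappa}\mathcal O,\qquad \mathcal Ow.$$

In both settings write
$$R=b\epsilon^s(1+O(\epsilon)),\qquad E=\sum_{i\le I}\epsilon^{-i}g_i(T),\qquad \widetilde E=\sum_{i\le\tilde I}\epsilon^{-i}\tilde g_i(T),$$
with nonzero leading terms. If $I>0$, then $g_I$ vanishes on $\Delta_I$. At the origin it also vanishes on $q^{-\kappa}\Delta_I$. If $\tilde I>0$, then $\tilde g_{\tilde I}$ vanishes on $\Delta_{\tilde I}$. Each of these Laurent polynomials has at most $2r$ nonzero roots.

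*Case 1: trivial origin, or $R(\infty)=1$.* We have $I\le2r$, so $c_r(O)\ge-4r$. At the origin, equality forces the roots of $g_I$ to be exactly $\Delta_{2r}$. Since $\tilde g_I(t)=g_I(q^\alpha t)$, this gives $\alpha=\kappa=0$.

*Case 2: all other situations with $s=0$.* Here $\tilde I=I$ and $\tilde g_I(t)=g_I(bt)$. The root sets $\Delta_I$ and $b\Delta_I$ are disjoint. So $I\le r$ and $c_r(O)\ge-2r$. At the origin, equality forces $\kappa=0$, since otherwise $q^{-\kappa}$ is a further root.

*Case 3: $s\ne0$.* Replacing $\tau$ by $\tau^{-1}$ if necessary, assume $s>0$. We have $\operatorname{ord}(e_jR_j)=\operatorname{ord}e_j+js$. If $I\ge\tilde I$, then $g_I$ involves only the powers $t^0,\dots,t^r$. If $\tilde I\ge I$, then $\tilde g_{\tilde I}$ involves only $t^{-r},\dots,t^0$. In either case $\max(I,\tilde I)\le r$, and
$$\operatorname{ord}(e_re_{-r})\ge-I-\tilde I+rs\ge r(s-2).$$
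Equality forces $I=\tilde I=r$. Then $g_I$ has no roots outside $\Delta_r$, so $\kappa=0$ at the origin.

Conversely, in the admissible cases these bounds are attained for every $r\ge1$ by $L^r$, with $L$ as follows.

| case | $L$ |
|---|---|
| 1, origin | $x^{-2}T^{-1}(T-1)(T-q)$ |
| 1, infinity | $z^2(T-2+T^{-1})$ |
| 2 | $\epsilon^{-1}T^{-1}(T-1)(T-b)$ |
| 3 | $\epsilon^{-1}(T-1+R_{-1}^{-1}T^{-1})$ |

At the origin $L$ and $\widetilde L$ preserve $\mathcal O$, and at infinity they satisfy Lemma 3.1. This is immediate in the first and third rows. In the last row,
$$\widetilde L=\epsilon^{-1}(RT-1+T^{-1}).$$
In the second row, write $R=1+\gamma/z+\cdots$. Then $R_{-1}=1-\gamma/z+\cdots$, and
$$\widetilde L=L+\gamma z(T-T^{-1})+O(1).$$

On the quadratic lattice we must also check that $L\in\mathcal A$. There $R(-z)=R_{-1}(z)=1/R(z-h)$, so $s=0$ and $b=\pm1$. The two resulting operators, $z^2(T-2+T^{-1})$ and $z(T-T^{-1})$, commute with $\iota$. This proves (i) and (ii) at these points.

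### 5.4 The logarithmic origin

Let $M=[x^\alpha v+\mu]$, where $Tv=v+1$. As before, $E\in\mathcal E_{r,0}$ means $EM\subset M$. The map $\partial_v(f+gv)=g$ commutes with all difference operators.

**Lower bound.** Suppose $E=\sum_{i\le I}x^{-i}g_i(T)\in\mathcal A_r$, with $g_I\neq0$, preserves a rank-two free $\mathcal O$-submodule $M'$. Put $V=\mathbb C+\mathbb Cv$. Let $V_n\subset V$ consist of the coefficients of $x^n$ in the elements of $M'\cap x^n\mathcal OV$. There are $n_1\le n_2$ such that $V_n$ is zero for $n<n_1$, a line for $n_1\le n<n_2$, and $V$ for $n\ge n_2$.

The map $g_I(q^n)+q^ng_I'(q^n)\partial_v$ sends $V_n$ into $V_{n-I}$. If $I>n_2-n_1$, it follows that $g_I$ vanishes at $q^n$ for $n_1\le n<n_2+I$, and vanishes doubly there for $n_2\le n<n_1+I$. These are $2I$ roots in total. Taking $M'=M$ and $r$ large gives $I\le r$. Hence $c_r(O)\ge-2r$.

If $\alpha<0$, then $E$ also preserves both
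$$M_1=M\cap\partial_v^{-1}M=[v+x^{-\alpha}\mu]\qquad\text{and}\qquad M+\partial_vM=x^\alpha M_1.$$
Apply the count to $M_1$ and to $x^\alpha M_1$. The second module supplies a root $q^{n_1+\alpha}$ beyond the $2I$ roots supplied by the first. So $I<r$ and $c_r(O)>-2r$ for large $r$.

**Construction for $\alpha\ge0$.** For an integer $\beta\ge0$ put
$$H=[x^\beta v],\qquad L=x^{-1}g(T),\qquad g(t)=(t-1)(t-q^\beta)/t.$$
Then
$$Lx^n=g(q^n)x^{n-1},\qquad L(x^nv)=g(q^n)x^{n-1}v+q^ng'(q^n)x^{n-1}. \tag{5}$$
So $L$ and $T^{\pm1}$ preserve $H$. Taking $\beta=\alpha$ proves (ii).

For general $\mu$, choose $\kappa\ge1$ with $x^\kappa\mu\in\mathcal O$, and take $\beta=\alpha+\kappa$. Then
$$x^\kappa M\subset H\subset M,$$
and both inclusions have codimension $\kappa$. We construct operators $P:H\to x^\kappa M$ and $Q:M\to H$ by the $\mathcal D$-operator method, which combines fixed operators with polynomials in $L$. For $\kappa=1$, $P$ has the shape $\frac12P_1(L)+\mathcal DP_2(L)$ used in [AD]. The determinants for $\kappa>1$ are in the spirit of [DI1].

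The space $x^\beta\mathcal O$ is stable under $L$ and $T$. It lies in $x^\kappa M$ because $\alpha\ge0$. The quotient $H/x^\beta\mathcal O$ has the topological basis
$$y_0,y_1,\ldots\ =\ 1,x,\dots,x^{\beta-1},\ x^\beta v,\ x^{\beta+1}v,\dots.$$
Here $Ty_n=q^ny_n$. By (5), $Ly_0=0$ and $Ly_n\in\mathbb C^*y_{n-1}$ for $n\ge1$. So the coordinate functionals satisfy $\phi_n\in\mathbb C^*\phi_0L^n$.

The subspace $x^\kappa M$ of $H$ is cut out by $\kappa$ independent finite combinations $\psi_1,\dots,\psi_\kappa$ of the $\phi_n$. Choose them with distinct highest indices $k_1,\dots,k_\kappa$. Then
$$\psi_iT^j=\phi_0Y_{ij}(L)\qquad(1\le i\le\kappa,\ 0\le j\le\kappa),$$
where $Y_{ij}$ is a polynomial of degree $k_i$ with leading coefficient $\gamma_iq^{jk_i}$, $\gamma_i\ne0$.

Let $P_0,\dots,P_\kappa$ be the signed maximal minors of $(Y_{ij})$, and set
$$P=\sum_{j=0}^\kappa T^jP_j(L).$$
Then $\psi_iP=0$ for all $i$, so $PH\subset x^\kappa M$. Every $P_j$ has degree at most $n=\sum k_i$. By Vandermonde's determinant, $P_0$ and $P_\kappa$ have degree exactly $n$. Thus the extreme shifts of $P$ are $-n$ and $n+\kappa$, and both extreme coefficients have order $-n$ at the origin.

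Next, since $\alpha\ge0$, the quotient $M/H$ is a $\kappa$-dimensional subspace of $(\mathbb C((x))+\mathcal Ov)/H$. The latter space has the basis
$$y'_0,y'_1,\ldots\ =\ x^{\beta-1}v,\dots,xv,\ v,\ x^{-1},x^{-2},\dots,$$
with $Ty'_k=q^{\beta-1-k}y'_k$ and $Ly'_k\in\mathbb C^*y'_{k+1}$. Choose a basis $w_i$ of $M/H$ with distinct highest indices, and write $T^jw_i=Y'_{ij}(L)y'_0$. The signed maximal minors $Q_j$ of $(Y'_{ij})$ give
$$Q=\sum_{j=0}^\kappa Q_j(L)T^j,\qquad QM\subset H.$$
For the same reason as before, there is $n'$ such that $Q$ has extreme shifts $-n'$ and $n'+\kappa$, with both extreme coefficients of order $-n'$.

For every $m\ge0$, the operator
$$E=x^{-\kappa}P\,T^{-\kappa}L^mQ$$
preserves $M$. Its extreme shifts are $\pm r$, where $r=n+n'+\kappa+m$, and both extreme coefficients have order $-r$. Hence $c_r(O)=-2r$ for all large $r$. This completes the proof of Proposition 5.1. ∎

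## 6. Proof of Theorem 2.2

In Steps 1–3 assume $TW=W$, and put $\nu=\sum_O\nu(O)$. All but finitely many orbits are free with a constant walk, and on these $c_r(O)=\nu(O)=0$. So Proposition 5.1(i) holds for all orbits simultaneously once $r$ is large.

**Step 1. A model in each class.** For $N\ge1$, use Lemma 2.1 to define an equivalent functional $u_N$ as follows. On folded lattices choose the base points of paired free orbits compatibly with $\iota$.

* On a free orbit put $\Lambda_k=A\cap B$ for $|k|\le N$. Outside this range, move one edge at a time along $\Gamma$, towards $B$ as $k$ increases and towards $A$ as $k$ decreases, stopping at the endpoints. By (2), $c_1(O)=\ell$.
* On a mirror orbit with $A=B$ even, take the constant walk. By (4), $c_1(O)=-2$.
* On any other mirror orbit, $A\cap B$ is odd. When $\ell>0$ this holds because $\sigma$ exchanges its two neighbours on $\Gamma$. Write $A\cap B=[v]$ with $\sigma v=-v$. Use the even vertex $[\epsilon v]$ for $a-N\le k\le N$. Outside this range, move through $[v]$ and along $\Gamma$ as before. By (4), $c_1(O)=(\ell+2)-2=\ell$.
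* At the origin take $[v]$ in the trivial type and $[x^Nv]$ otherwise.

Together with Proposition 5.1(ii), this gives $c_1\le\nu$ for $u_N$. Lemmas 3.3 and 4.2 now give
$$2\ \ge\ \dim\mathcal K_1(u_N)\ \ge\ 2-\nu/\deg x.$$
Hence **$\nu\ge0$, and $u_N$ is classical if $\nu=0$.**

**Step 2. Necessity.** Let $D\in\mathcal K(u)$ be nonscalar. By Lemma 3.2 its extreme shifts are $\pm r$ for some $r\ge1$. Replacing $D$ by a power makes $r$ as large as we wish. Put $E=D^t$, and let $\operatorname{ord}_O$ denote the sum of the orders at the points of $O$. Then
$$0=\sum_O\operatorname{ord}_O(e_re_{-r})\ \ge\ \sum_Oc_r(O)\ \ge\ r\nu\ \ge\ 0.$$
So equality holds on every orbit. Therefore $u$ is admissible, $\nu=0$, and every $u_N$ is classical.

Since $f_j=e_jR_j$ and $R_{-r}=1/T^{-r}R_r$, we also obtain
$$\operatorname{ord}_O(f_rf_{-r})=r\nu(O). \tag{6}$$
Both sides are multiplied by $m$ when $D$ is replaced by $D^m$. So (6) holds for every nonscalar element of $\mathcal K(u)$.

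**Step 3. If $\nu=0$, then $u_N$ is regular for large $N$.** Let $L=f_1T+f_0+f_{-1}T^{-1}$ be a nonscalar element of $\mathcal K_1(u_N)$. It suffices to show that its diagonal entries are distinct. Its eigenpolynomials then form an orthogonal basis. None has norm zero, because the series $S_N$ of $u_N$ is not rational.

Write $S_N\equiv\rho_NS\pmod{\mathbb C(x)}$, and let $\deg$ denote the degree at $z=\infty$. By (1),
$$\frac{f_1}{Tf_{-1}}=R\,\frac{T(\rho_N\eta)}{\rho_N\eta}. \tag{7}$$
Together with (6) at infinity, this determines the degrees of $f_1$ and $f_{-1}$.

* *Multiplicative case, $s\ne0$.* Exactly one of $f_{\pm1}(\infty)$ is nonzero. The diagonal entries are $cq^{\pm n}+c'$ with $c\neq0$, so they are distinct.
* *Additive case, $R(\infty)\ne1$.* Both $f_{\pm1}$ have degree at most one, and $f_1-f_{-1}$ has degree one. The diagonal entries are a nonconstant linear function of $n$.

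In the two remaining cases we claim that $\deg\rho_N\to\infty$. Suppose that every free orbit has $\ell=0$, that every mirror orbit has $A=B$ even, and that the origin, if present, is trivial. The table then gives $\nu=-4$ or $\nu=-8$, a contradiction. So some orbit in $Z$ is of another kind. When $N$ increases by one, each vertex of the model therefore stays the same or shrinks, and at least one shrinks strictly. Thus $\rho_{N+1}/\rho_N$ is a nonconstant polynomial, which proves the claim.

* *Multiplicative case, $s=0$.* The diagonal entries are $c(\gamma_Nq^n+q^{-n})+c'$ with $c\ne0$. By (7), $\gamma_N$ is a fixed nonzero constant times $q^{\deg\rho_N}$. A coincidence requires $\gamma_Nq^{n+m}=1$ with $n,m\ge0$, which is impossible for large $N$.
* *Additive case, $R(\infty)=1$.* Here $f_{\pm1}\sim cz^2$ with $c\ne0$. The ratio (7) is $1+\gamma_Nh/z+\cdots$, where $\gamma_N$ is a fixed constant plus $\deg\rho_N$. The diagonal entry at $z^n$ is $ch^2n(n+1+\gamma_N)+c'$. These entries are distinct for $n\ge0$ once $N$ is large.

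**Step 4. Conclusion.** Steps 2 and 3 show that a Krall functional with $TW=W$ satisfies (b). By Lemma 3.2, this gives (a) ⇒ (b).

Assume (b). Lemma 3.2 and Step 2, applied to the classical functional in the class, give $TW=W$ and $\nu=0$. Admissibility and Proposition 5.1 give $c_r=0$ for all large $r$. By Lemma 4.2,
$$\dim\mathcal K_r\ge r-C$$
for a constant $C$. By Lemma 3.3 this dimension increases by at most one at each step. So it increases at all but finitely many steps, which proves (c).

Finally, assume (c), so that in particular $u$ is Krall. A generic linear combination of operators with extreme shifts $\pm r$ and $\pm(r+1)$ has nonzero coefficients at both $T^r$ and $T^{r+1}$. It is primitive, which proves (a). ∎

## 7. Explicit forms

By (6), the numbers $\nu(O)$, and hence the lengths $\ell$, can be read from any second-order operator $f_1T+f_0+f_{-1}T^{-1}$ of the class. Call the class *nonresonant* if:

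* $f_1f_{-1}$ has total order at most $1$ on each free orbit;
* it has total order $-2$ on each mirror orbit;
* the origin, if present, is not logarithmic.

**Corollary 7.1.** In a nonresonant class, the Krall functionals are exactly
$$\prod_{f_{-1}(\zeta)=0}\ \prod_{k\in J_\zeta}\bigl(x-x(\tau^k\zeta)\bigr)\ \prod_{f_1(\zeta)=0}\ \prod_{k\in J_\zeta}\bigl(x-x(\tau^{-k}\zeta)\bigr)\ u_0. \tag{8}$$
Here $u_0$ is a classical functional of the class, with operator $f_1T+f_0+f_{-1}T^{-1}$. The point $\zeta$ runs over zeros on free orbits, and the $J_\zeta$ are finite sets of nonnegative integers. On folded lattices the second product is omitted, since it describes the same points as the first.

*Proof.* Admissibility permits a choice only on free orbits with $\ell=1$, and in the exponent $\alpha$ at a split origin. On such an orbit, $\Gamma$ is an edge $M'\subset M$.

By (2) and (6), the walk of a classical functional changes vertex exactly once on each of these orbits. Conversely, an admissible functional with this property has $c_1\le0$, by (2), (4) and Proposition 5.1(ii). So it is classical by Lemma 4.2.

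If $\Lambda_{k-1}\subsetneq\Lambda_k$, then (2) gives $e_1(\zeta_{k-1})=0$, that is, $f_{-1}(\zeta_k)=0$. Similarly, $\Lambda_{k+1}\subsetneq\Lambda_k$ gives $f_1(\zeta_k)=0$. By (2) and (6), these account for all zeros on free orbits. Hence the half-orbits in (8) are exactly the places where $u_0$ has the larger vertex $M$.

Multiplication by $x-\xi$ replaces the vertex over $\xi$ by its Christoffel neighbour. So (8) is admissible. Conversely, every admissible walk is obtained from a walk with one change by replacing $M$ with $M'$ at finitely many places. Lemma 2.1 and Theorem 2.2 finish the proof. ∎

For the $q$-Meixner operator, the three half-orbits in (8) are the three progressions attached to the $\mathcal D$-operators of [AD]. In nonresonant classes, their pattern is therefore exhaustive on every lattice.

**The linear lattice.** Only condition 1 of admissibility applies, so Askey's problem has a short answer. The Krall functionals are exactly those obtained from a classical functional, with step a multiple of $h$, by moving finitely many vertices along the finite geodesics $\Gamma$.

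In particular, each class contains only countably many Krall functionals up to scalars. If $u$ is Krall and $\xi$ is fixed, then $u+t\delta_\xi$ is Krall for at most one $t\ne0$. Indeed, the vertices $[v+t/\epsilon]$ are distinct neighbours of $[\epsilon v]$, and a geodesic contains at most two of them.

For a resonant example take $h=1$ and the Meixner functional $\sum_{k\ge0}c^k\delta_k$, with $0<c<1$. Then $TS=cS+1/(x+1)$. The only nontrivial geodesic belongs to the orbit $\mathbb Z$, and consists of
$$[S-1/x],\qquad[xS],\qquad[S].$$
So, up to scalars, the Krall functionals in this class are exactly
$$\sum_{k\in X}c^k\prod_{j\in J}(k-j)\,\delta_k,$$
where $J\subset\mathbb Z$ is finite and $X\subset\mathbb Z$ differs from $\mathbb Z_{\ge0}$ by a finite set. This explains the removal of mass points in [D3].

**The Askey–Wilson lattice.** Take nonzero parameters $a_1,\dots,a_4$, and
$$f_1(z)=\frac{\prod_{i=1}^4(1-a_iz)}{(1-z^2)(1-qz^2)},\qquad f_{-1}(z)=f_1(1/z).$$
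The class is nonresonant when no $a_i^2$, $a_ia_j$ or $a_i/a_j$, $i\ne j$, lies in $q^{\mathbb Z}$. Formula (8) is then the complete list.

If exactly $m\ge2$ of the parameters lie on one mirror orbit, then (6) gives $\ell=2m-2$ there. At finitely many pairs $\zeta\ne\iota\zeta$ of that orbit, one may choose any neighbour of any of the $2m-3$ interior vertices of $\Gamma$. The Geronimus neighbours give arbitrarily many continuous parameters. Compare the constructions in [HI, I] and, for the quadratic lattice, [D4].

By Theorem 2.2, mirror orbits with $\ell>0$ and the logarithmic origin are the only sources of continuous parameters within a class, apart from scaling, on any of the four lattices.
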